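\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\bir}{\mathrm{bir}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title[Higher direct images in the Chevalley--Warning range]{Higher direct images of the structure sheaf in the Chevalley--Warning range}
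\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to Y$ be a proper morphism of connected regular noetherian schemes whose generic fiber is birational to a smooth Fano complete intersection. We show that $Rf_*\sO_X=\sO_Y$. Nothing is assumed about the residue characteristics or the other fibers.
\end{abstract}

\maketitle

\section{Introduction}

We say that a closed subvariety of a weighted projective space $\PP_K(w_0,\dots,w_n)$ has \emph{small degree} if it is, as a set, the common zero locus of weighted homogeneous polynomials of positive degrees $d_1,\dots,d_r$ with
\[d_1+\dots+d_r<w_0+\dots+w_n.\]
In $\PP^n$ this is the condition of Chevalley and Warning. Examples are the point $\Spec K$, smooth Fano complete intersections, del Pezzo surfaces of degree at most $4$, and quartic and sextic double solids. Our main result is the following.

\begin{thm}\label{main}
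Let $f:X\to Y$ be a proper and surjective morphism between connected regular noetherian schemes. Suppose that the generic fiber of $f$ is a variety of small degree, or is birational to a smooth variety of small degree. Then
\[f_*\sO_X=\sO_Y\quad\text{and}\quad R^if_*\sO_X=0\quad\text{for all }i\ge1.\]
\end{thm}

For instance, every regular proper model over $\Z_p$ of a smooth cubic or quartic threefold has $H^i(X,\sO_X)=0$ for $i\ge 1$, including for $p=2$ and $p=3$.

The generic fiber is $\Spec K$ exactly when $f$ is birational. In that case the vanishing is due to Hironaka for varieties in characteristic zero \cite{Hir64}, and to Chatzistamatiou and R\"ulling for varieties over a perfect field \cite{CR11} and for projective morphisms of excellent regular schemes \cite[Theorem~1.1]{CR15}. Amazeen treated proper morphisms of smooth schemes over an excellent Dedekind domain \cite{Ama26}. For $R^1f_*$ see also \cite{Lod22,IY24}, and for related birational invariants over non-archimedean fields see \cite{MRS26}. Theorem~\ref{main} contains \cite[Theorem~1.1]{CR15}, without projectivity or excellence, and extends it to positive relative dimension.

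Two kinds of results were available in positive relative dimension. For regular models over a discrete valuation ring of mixed characteristic, Berthelot, Esnault and R\"ulling proved that the vanishing of $H^i(\sO)$ on the generic fiber implies the vanishing, up to torsion, of the Witt vector cohomology of the special fiber \cite{BER12}. This does not control the torsion in $H^i(X,\sO_X)$. For smooth varieties over a perfect field, the action of correspondences gives integral results when the generic fiber has an integral decomposition of the diagonal, see \cite{CR11,BRS22}. But a Fano complete intersection often has no such decomposition. Its torsion order divides $\prod d_b!$ and can be greater than $1$ even over an algebraically closed field \cite{CL17}. The main point of Theorem~\ref{main} is that it also holds at the primes dividing the torsion order.

The degree bound is sharp, since a hypersurface of degree $n+1$ in $\PP^n$, $n\ge2$, has $H^{n-1}(\sO)\neq0$. The theorem is false for arbitrary Fano fibers, by the irregular Fano varieties of \cite{Mad16,WW26}. Nor is it enough that the generic fiber has no higher cohomology: an Enriques surface in characteristic $2$ with $H^2(\sO)\ne0$ lifts to characteristic zero \cite{Lie15}.

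We give two applications. The first concerns the remaining fibers of $f$.

\begin{thm}\label{fibers}
Let $f:X\to Y$ be as in Theorem~\ref{main}, and let $y:\Spec k\to Y$ be a geometric point.
\begin{enumerate}
\item If $f$ is flat, then $H^0(X_y,\sO)=k$ and $H^i(X_y,\sO)=0$ for all $i\ge1$.
\item If $k$ has characteristic $p>0$, then $H^i_{\text{\rm\'et}}(X_y,\Z/p)=0$ for all $i\geq1$.
\end{enumerate}
\end{thm}

The second concerns the question, raised in \cite{CR15}, of which singularities the target of a birational morphism may have.

\begin{thm}\label{singular}
Let $S$ be a connected regular noetherian scheme. Let $Y\subset\PP^n_S$ be an integral subscheme of codimension $r$, defined by forms of positive degrees $d_1,\dots,d_r$ with $\sum d_b\le n$. Suppose that the generic fiber of $Y\to S$ is smooth, and that $Y$ is regular outside a closed subset which is finite over $S$. Then $R\pi_*\sO_X=\sO_Y$ for every proper birational morphism $\pi:X\to Y$ with $X$ regular.
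\end{thm}

Theorem~\ref{main} follows from Theorems~\ref{annihilator} and~\ref{nu-one} below, which rest on a variant of the torsion order. Let $V$ be a projective variety over $K$, let $L=K(V)$, and let $x\in V(L)$ be the generic point. For a field $F\supset K$, a point $v\in V(F)$ has a class $[v]$ in the Grothendieck group $G_0(V_F)$ of coherent sheaves.

\begin{definition}\label{def-nu}
A morphism of projective $L$-schemes $y:\Sigma\to V_L$ is \emph{tied to $x$} if
\[[y(s)]=[x]\quad\text{in }G_0(V_{k(s)}),\quad\text{for every point }s\in\Sigma.\]
Let $J_x\subset G_0(V_L)$ be the subgroup of all classes $y_*\zeta$, with $y$ tied to $x$ and $\zeta\in G_0(\Sigma)$. We define $\nu(V)\ge0$ to be the generator of the group
\[\{\chi(V,\gamma)\mid \gamma\in G_0(V),\ \gamma_L\in J_x\}\subset\Z.\]
\end{definition}

If $N[x]\in\CH_0(V_L)$ comes from a zero-cycle on $V$, then $\nu(V)$ divides $N$: take $\Sigma=\Spec L$. Thus $\nu(V)$ divides the torsion order.

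\begin{thm}\label{annihilator}
Let $f:X\to Y$ be a proper and surjective morphism between connected regular noetherian schemes, with function fields $K(X)\supset K$. In each of the following cases, the integer $N$ annihilates $f_*\sO_X/\sO_Y$ and all $R^if_*\sO_X$, $i\ge1$.
\begin{enumerate}
\item The generic fiber $X_K$ is projective, and $N=\nu(X_K)$.
\item There are fields $K=K_0\subset\dots\subset K_m=K(X)(t_1,\dots,t_s)$, with indeterminates $t_1,\dots,t_s$, such that $K_j$ is the function field of a smooth projective variety $V_j$ over $K_{j-1}$, and $N=\prod_j\nu(V_j)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{nu-one}
Every variety $V$ of small degree has $\nu(V)=1$.
\end{thm}

In particular, Theorem~\ref{main} remains true for generic fibers that are stably birational to an iterated fibration in smooth varieties of small degree.

The proof of Theorem~\ref{annihilator} is a diagonal argument in the manner of Bloch and Srinivas \cite{BS83}. As in \cite{CR15}, one has to show that vertical contributions act by zero. We use traces of perfect complexes \cite{Ill71} in place of fundamental classes, so that sheaves with support of any dimension can act. Euler characteristics then take the place of degrees of zero-cycles, a substitution familiar from \cite{ELW15}.

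For Theorem~\ref{nu-one} we fix a prime $\ell$ and take for $\Sigma$ a space of chains of rational curves starting at $x$. It is a version of the quasimap spaces of \cite{CK10}, and its toric description is close to \cite{Blu15}. Its Euler characteristics are governed by a Hilbert series of the type that occurs in quantum $K$-theory \cite{GT14}. The decisive observation is that, for curves of degree $\ell^m$ with $m$ large, this series keeps a pole modulo $\ell$.

Section~\ref{sec-adm} contains a flattening lemma, and Section~\ref{sec-tr} constructs the action of $G_0$. The diagonal argument is in Section~\ref{sec-red}, and the chains are studied in Section~\ref{sec-chains}. The theorems are proved in Section~\ref{sec-proofs}.

We leave the following questions open.
\begin{enumerate}
\item Does Theorem~\ref{main} hold whenever the generic fiber is smooth and separably rationally connected? This is the natural general statement, and we do not prove it. It would follow if $\nu(V)=1$ for all such varieties.
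\item Can the degree bound in Theorem~\ref{singular} be replaced by the assumption that $Y$ is pseudo-rational?
\end{enumerate}

\subsection*{Conventions}
All schemes are noetherian. A variety is an integral separated scheme of finite type over a field. In Sections~\ref{sec-adm}--\ref{sec-red}, with the exception of Lemma~\ref{injective}, all schemes carry an ample invertible sheaf. A $Z$-scheme is projective if it admits a closed immersion into some $\PP^N_Z$. A \emph{modification} of an integral scheme $Z$ is a projective birational morphism $Z'\to Z$ with $Z'$ integral.

\section{Admissible sheaves}\label{sec-adm}

In this section and the next, $Z$ is an integral scheme with function field $L$, and $p:W\to Z$ is a projective morphism.

\begin{definition}
A coherent sheaf on $W$ is \emph{elementary} if it is flat over $Z$, or if it is a sheaf on $W_D$ that is flat over $D$, for some effective Cartier divisor $D\subset Z$. In the second case we call it an \emph{elementary torsion sheaf}. A coherent sheaf is \emph{admissible} if it has a finite filtration with elementary quotients.
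\end{definition}

An admissible sheaf $\sF$ has Tor-dimension at most $1$ over $Z$. If $Z'\to Z$ is dominant and $Z'$ is integral, then effective Cartier divisors pull back to effective Cartier divisors. Hence $\mathrm{Tor}_j^{\sO_Z}(\sF,\sO_{Z'})=0$ for $j>0$, and the pullback $\sF_{Z'}$ is admissible. If $\sF_L=0$, then all nonzero quotients of the filtration are elementary torsion sheaves.

\begin{lemma}\label{wellorder}
Fix $N$ and $r$. The Hilbert functions of the graded quotients of $k[x_0,\dots,x_N]^r$, where $k$ runs over all fields, form a well-ordered set for the lexicographic order.
\end{lemma}

\begin{proof}
Suppose that $h_1>h_2>\cdots$. By passing to initial submodules, we can realize $h_j$ as the Hilbert function of the quotient by a monomial submodule $E_j$, over one fixed field. In each degree there are only finitely many possibilities for $E_j$. After passing to a subsequence, the $E_j$ therefore converge degree by degree to a submodule $E_\infty$. Let $h_\infty$ be the Hilbert function of the quotient by $E_\infty$. Then $h_\infty\le h_{j+1}<h_j$ for all $j$. But $E_\infty$ is finitely generated, so $E_\infty\subset E_j$ for large $j$. This gives $h_j\le h_\infty$, a contradiction.
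\end{proof}

The next lemma is a variant of flattening by blowing up Fitting ideals \cite{RG71}, in which the torsion is kept.

\begin{lemma}\label{flatten}
For every coherent sheaf $\sF$ on $W$ there is a modification $Z'\to Z$ such that $\sF_{Z'}$ is admissible.
\end{lemma}

\begin{proof}
We may assume that $W=\PP^N_Z$ and, after a twist, that $\sF$ is globally generated. It then suffices to prove the following. Let $M$ be a quasi-coherent graded module which, locally on $Z$, is a quotient of $\sO_Z[x_0,\dots,x_N]^r$. Then after a modification, $M$ has a finite graded filtration whose quotients are flat over $Z$ or over an effective Cartier divisor.

For $z\in Z$ put $h_z(j)=\dim M_j\otimes k(z)$. By generic flatness and noetherian induction, only finitely many functions $h_z$ occur. Let $h$ be the lexicographically largest one. We argue by induction on $h$, using Lemma~\ref{wellorder}. Put
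\[\sI=\sum_j\Fitt_{h(j)-1}(M_j),\qquad\text{where }\Fitt_{-1}=0.\]
A point $z$ lies in $D=V(\sI)$ if and only if $h_z(j)\ge h(j)$ for all $j$, that is, if and only if $h_z=h$. Moreover $M_j/\sI M_j$ is locally free of rank $h(j)$ on $D$. If $\sI=0$ we are done. Otherwise we blow up $\sI$. Since Fitting ideals commute with base change, we may then assume that $D$ is an effective Cartier divisor.

The module $M'=\sI M$ is locally a quotient of $M$. We claim that its Hilbert functions satisfy $h'_z<h$ for all $z$. For $z\notin D$ we have $h'_z=h_z<h$. Let $z\in D$ and write $\sI_z=(a)$. There is a $j$ with $\Fitt_{h(j)-1}(M_j)_z=(a)$. This ideal is generated by the entries of the matrix of a minimal presentation of $M_{j,z}$. So that matrix has the form $aB$, where some entry of $B$ is a unit. Since $aM_{j,z}\cong\operatorname{coker}B$, we get $h'_z(j)<h(j)$. As $h'_z\le h$ in every degree, the claim follows.

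The sequence $0\to M'\to M\to M/\sI M\to0$ stays exact under further modifications, because $M/\sI M$ is flat over $D$. We conclude by applying the induction hypothesis to $M'$.
\end{proof}

A complex $\sM\in D^b_{\rm coh}(W)$ is \emph{$Z$-perfect} if it has finite Tor-dimension over $Z$. For $g:Z'\to Z$ we write $\LL g^*\sM=\sM\otimes^{\LL}_{\sO_Z}\sO_{Z'}$. This complex lives on the derived fiber product of $W$ and $Z'$ over $Z$. Its cohomology sheaves are coherent sheaves on the ordinary fiber product $W_{Z'}$, and they can be computed after embedding $W$ into $\PP^N_Z$.

\begin{lemma}\label{flatten-complex}
If $\sM$ is $Z$-perfect, there is a modification $g:Z'\to Z$ such that all $\sH^j(\LL g^*\sM)$ are admissible.
\end{lemma}

\begin{proof}
We may assume that $W=\PP^N_Z$. The complexes $\LL g^*\sM$ are concentrated in a finite range of degrees that does not depend on $g$. Suppose that $\sH^j(\sM)$ is admissible for $j>c$. These sheaves are Tor-independent of every modification $g:Z'\to Z$. Hence $\sH^j(\LL g^*\sM)=\sH^j(\sM)_{Z'}$ for all $j\ge c$. By Lemma~\ref{flatten} we can make $\sH^c$ admissible as well. Descending induction on $c$ finishes the proof.
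\end{proof}

\section{Traces}\label{sec-tr}

\subsection{The trace of a cohomology class}
Let $\alpha\in H^i(W,\sO_W)$, regarded as a morphism $\sO_W\to\sO_W[i]$. If $\sM$ is $Z$-perfect, then $P=Rp_*\sM$ is a perfect complex on $Z$, and $\alpha$ induces a morphism $P\to P\otimes\sO_Z[i]$. We denote its trace by
\[\tr(\alpha\mid\sM)\in H^i(Z,\sO_Z).\]
We keep the letter $\alpha$ for its pullback to any $W_{Z'}$. The following rules hold.
\begin{enumerate}
\item[(T1)] $\tr(\alpha\mid\sM)$ is additive in distinguished triangles of $Z$-perfect complexes.
\item[(T2)] $\tr(h^*\alpha\mid\sM')=\tr(\alpha\mid Rh_*\sM')$, for a morphism $h:W'\to W$ of projective $Z$-schemes and a $Z$-perfect complex $\sM'$ on $W'$.
\item[(T3)] $\tr(p^*\beta\mid\sM)=\chi(W_L,\sM_L)\cdot\beta$, for $\beta\in H^i(Z,\sO_Z)$.
\item[(T4)] If $g:Z'\to Z$ is a morphism such that all $\sH^j(\LL g^*\sM)$ are $Z'$-perfect, then
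\[g^*\tr(\alpha\mid\sM)=\sum_j(-1)^j\tr(\alpha\mid\sH^j(\LL g^*\sM)).\]
\end{enumerate}
For (T1), represent the triangle by a two-step filtered complex. Tensoring with $\alpha$ and applying $Rp_*$ are operations on the filtered derived category. The trace of a morphism in that category is the sum of its traces on the graded pieces \cite[V.3.7]{Ill71}. Rules (T2) and (T3) follow from the projection formula.

For (T4), let $\mathbf p':\mathbf W'\to Z'$ be the derived base change of $p$. There is a natural isomorphism $\LL g^*Rp_*\cong R\mathbf p'_*\LL g^*$ \cite[Proposition~3.10]{BFN10}. So the left-hand side is the trace of $\alpha$ on $R\mathbf p'_*\LL g^*\sM$. The arguments for (T1) and (T2) are valid on $\mathbf W'$. Apply the first to the truncations of $\LL g^*\sM$, and the second to the closed immersion $W_{Z'}\to\mathbf W'$.

\begin{lemma}\label{injective}
Let $\pi:X'\to X$ be a proper birational morphism of integral schemes, with $X$ regular. Then $\pi^*:H^i(X,\sO_X)\to H^i(X',\sO_{X'})$ is injective.
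\end{lemma}

\begin{proof}
The complex $R\pi_*\sO_{X'}$ is perfect of rank one. As in (T3), the trace of $\pi^*\beta$ on it is $\beta$.
\end{proof}

\begin{lemma}\label{torsion}
If $\sF$ is an elementary torsion sheaf, then $\tr(\alpha\mid\sF)=0$.
\end{lemma}

\begin{proof}
Let $\sF$ be flat over $\iota:D\hookrightarrow Z$, and fix an embedding $W\subset\PP^N_Z$. For $m\gg0$ we have $Rp_*\sF(m)=\iota_*E$ with a vector bundle $E$ on $D$. The action of $\alpha$ on $\iota_*E$ comes from an element of $\mathrm{Ext}^i_D(E,E)=H^i(D,\mathcal{E}nd_D(E))$. Its trace is the image of this element under the map induced by
\[\iota_*\mathcal{E}nd_D(E)\longrightarrow R\mathcal{E}nd_Z(\iota_*E)\xrightarrow{\ \tr\ }\sO_Z.\]
The composite is a morphism of sheaves from a torsion sheaf to $\sO_Z$, so it is zero. Thus $\tr(\alpha\mid\sF(m))=0$ for $m\gg0$. The exact Koszul sequence
\[0\to\sF(m)\to\sF(m+1)^{N+1}\to\dots\to\sF(m+N+1)\to0\]
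and (T1) give the same for all $m$, by descending induction.
\end{proof}

We put
\[H^i_{\bir}(Z)=\varinjlim_{Z'\to Z}H^i(Z',\sO_{Z'}),\]
where the limit runs over the directed system of modifications. By taking strict transforms, this group is contravariant for dominant morphisms of integral schemes.

\begin{proposition}\label{action}
There is a unique homomorphism
\[T_\alpha:G_0(W_L)\longrightarrow H^i_{\bir}(Z)\]
such that $T_\alpha([\sM_L])$ is the class of $\tr(\alpha\mid\sM)$, for every modification $Z'\to Z$ and every $Z'$-perfect complex $\sM$ on $W_{Z'}$. It has the following properties.
\begin{enumerate}
\item It commutes with base change along dominant morphisms of integral schemes $Z_1\to Z$.
\item $T_\alpha(h_*\zeta)=T_{h^*\alpha}(\zeta)$, for a morphism $h:W'\to W$ of projective $Z$-schemes.
\item $T_{p^*\beta}(\zeta)=\chi(\zeta)\cdot\beta$, for $\beta\in H^i(Z,\sO_Z)$.
\item $T_\alpha([\sigma_L])=\sigma^*\alpha$, for a section $\sigma:Z\to W$.
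\end{enumerate}
\end{proposition}

\begin{proof}
All traces in this proof are taken in $H^i_{\bir}(Z)$. First let $\sM$ be $Z'$-perfect with $\sM_L=0$. By Lemma~\ref{flatten-complex}, (T4) and (T1), its trace is a linear combination of traces of elementary torsion sheaves. Hence $\tr(\alpha\mid\sM)=0$ by Lemma~\ref{torsion}.

Now let $F$ be a coherent sheaf on $W_L$. By Lemma~\ref{flatten} it has an admissible extension $\sF$ over some modification. We put $T_\alpha(F)=\tr(\alpha\mid\sF)$. By (T4), this does not change under further modifications. Let $\sF_1$ and $\sF_2$ be two admissible extensions over the same modification, and let $j$ be the inclusion of the generic fiber. The coherent sheaf $\sF_3=\sF_1\times_{j_*F}\sF_2$ maps to $\sF_1$ and $\sF_2$, isomorphically on the generic fiber. After pulling back to a further modification, all three sheaves are admissible. The first paragraph applies to the cones of the two maps, and shows that the three traces agree. So $T_\alpha(F)$ is well defined.

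Let $0\to F'\to F\to F''\to0$ be exact. Extend the surjection to a surjection $\sF\to\sF''$, and make $\sF''$ admissible. Then take the kernel $\sF'$ and make it admissible. The second modification preserves exactness, since $\sF''$ is admissible. By (T1), $T_\alpha$ is additive and thus defined on $G_0(W_L)$. The formula for an arbitrary $\sM$ follows from Lemma~\ref{flatten-complex} and (T4).

Properties (1), (2) and (3) follow from (T4), (T2) and (T3), applied to admissible extensions. Property (4) is a special case of (2) and (3).
\end{proof}

\section{Reductions}\label{sec-red}

\begin{proposition}\label{diagonal}
Let $p:W\to Y$ be a projective and surjective morphism of integral schemes with generic fiber $V$, and let $\alpha\in H^i(W,\sO_W)$. Then the class of $\nu(V)\cdot\alpha$ in $H^i_{\bir}(W)$ comes from $H^i_{\bir}(Y)$. If $Y$ is regular, it comes from $H^i(Y,\sO_Y)$.
\end{proposition}

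\begin{proof}
We use the notation of Definition~\ref{def-nu}. Let $\gamma\in G_0(V)$ with $\gamma_L\in J_x$. We will show that
\begin{equation}\label{eq-diag}
\chi(\gamma)\cdot\alpha=p^*T_\alpha(\gamma)\quad\text{in }H^i_{\bir}(W).
\end{equation}
This gives both assertions. Indeed, if $Y$ is regular then every coherent sheaf on $W$ is $Y$-perfect, so that $T_\alpha(\gamma)$ comes from $H^i(Y,\sO_Y)$.

Put $Z=W$. We regard $W\times_YZ$ as a $Z$-scheme, with generic fiber $V_L$ and with the class $\alpha_1=\mathrm{pr}_1^*\alpha$. By Proposition~\ref{action}(1) we have $p^*T_\alpha(\gamma)=T_{\alpha_1}(\gamma_L)$. So it suffices to prove
\begin{equation}\label{eq-tied}
T_{\alpha_1}(y_*\zeta)=\chi(\zeta)\cdot\alpha,
\end{equation}
for all $y:\Sigma\to V_L$ tied to $x$ and all $\zeta\in G_0(\Sigma)$. We use induction on $\dim\Sigma$. Closed subschemes of $\Sigma$ are again tied to $x$. We may therefore assume that $\Sigma$ is integral, and it is then enough to prove \eqref{eq-tied} for a single class $\zeta$ of rank one.

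By taking the closure of a graph, we find an integral projective $Z$-scheme $q:S\to Z$ with generic fiber $\Sigma$, such that $y$ extends to a $Y$-morphism $\bar y:S\to W$. The morphisms $\bar y$ and $q$ define two sections of $W\times_YS\to S$. Since $y$ is tied to $x$, their generic points have the same class in $G_0(V_{L(\Sigma)})$. Proposition~\ref{action}(4), applied over the base $S$, gives $\bar y^*\alpha=q^*\alpha$ in $H^i_{\bir}(S)$. Thus there is a modification $\mu:S'\to S$ with $\mu^*\bar y^*\alpha=\mu^*q^*\alpha$. The class $\zeta=\mu_*[\sO_{S'_L}]$ has rank one. By Proposition~\ref{action}(2),(3),
\[T_{\alpha_1}(y_*\zeta)=T_{\mu^*\bar y^*\alpha}([\sO_{S'_L}])=T_{\mu^*q^*\alpha}([\sO_{S'_L}])=\chi(\zeta)\cdot\alpha.\qedhere\]
\end{proof}

\begin{proposition}\label{birational}
Let $V$ and $V'$ be birational projective varieties over $K$. If $V$ is smooth, then $\nu(V')$ divides $\nu(V)$.
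\end{proposition}

\begin{proof}
Let $\Gamma\subset V\times V'$ be the closure of the graph. For a field $F\supset K$ the scheme $V_F$ is regular, so the kernel $\sO_\Gamma$ defines a homomorphism $\Phi:G_0(V_F)\to G_0(V'_F)$. For $v\in V(F)$, the class $\Phi([v])$ is that of the derived fiber of $\sO_\Gamma$ over $v$. In particular $\Phi([x])=[x']$ for the generic points $x\in V(L)$ and $x'\in V'(L)$.

The sheaf $\sO_\Gamma$ is $V$-perfect. Its derived base change along $\Gamma\to V$ is a complex on $\Gamma\times V'$, which maps to the structure sheaf of the graph of $\Gamma\to V'$. The cone $\sM$ of this map is $\Gamma$-perfect and has generic fiber zero. By Lemma~\ref{flatten-complex}, there is a modification $\Gamma'\to\Gamma$ over which the cohomology sheaves of $\sM$ become extensions of elementary torsion sheaves. A derived fiber of an elementary torsion sheaf has class zero, because its $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$ are isomorphic. Writing $a:\Gamma'\to V$ and $b:\Gamma'\to V'$ for the projections, we obtain
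\begin{equation}\label{eq-phi}
\Phi([a(z)])=[b(z)],\quad\text{for every field-valued point $z$ of }\Gamma'.
\end{equation}

Let $\gamma\in G_0(V)=K_0(V)$ satisfy $\gamma_L=y_*\zeta$, with $y:\Sigma\to V_L$ tied to $x$. The class $u=a_*[\sO_{\Gamma'}]$ has rank one, so it is a unit in $K_0(V)$. Put
\[\gamma'=b_*a^*(u^{-1}\gamma)\in G_0(V').\]
By the projection formula we have $\chi(\gamma')=\chi(\gamma)$, and $(u^{-1}\gamma)_L$ is the direct image of a class on $\Sigma$. Taking the alternating sum of the Tor sheaves over the regular scheme $V_L$, we see that $\gamma'_L$ is the direct image of a class on $\Sigma'=\Sigma\times_V\Gamma'$. At a point $(s,z)$ of $\Sigma'$, equation \eqref{eq-phi} gives
\[[b(z)]=\Phi([y(s)])=\Phi([x])=[x'].\]
So $\Sigma'\to V'_L$ is tied to $x'$, and $\gamma'_L\in J_{x'}$.
\end{proof}

\section{Chains of rational curves}\label{sec-chains}

\subsection{Setup}
Let $V\subset\PP_K(w_0,\dots,w_n)$ be a variety of small degree, cut out as a set by $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$. Fix a prime $\ell$, a common multiple $w$ of the weights, and an integer $m\geq1$, which will be chosen in Lemma~\ref{pole}. Put $\delta=w\ell^m$.

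Let $\Lambda=\Z^\delta$, with basis $e_1,\dots,e_\delta$, and put $e_0=0$. Let $\TT$ be the split torus with character group $\Lambda$. We consider the $\Lambda$-graded polynomial ring $A$ over $K$ in the following variables:
\begin{align*}
&v_{a,j}\quad(0\le a\le n,\ 1\le j\le\delta,\ w\mid w_aj),&&\deg v_{a,j}=w_ae_j,\\
&s_j\quad(1\le j<\delta),&&\deg s_j=2e_j-e_{j-1}-e_{j+1}.
\end{align*}
We put $v_{a,j}=0$ if $w\nmid w_aj$, and $s_\delta=0$. We write $v_j=(v_{0,j},\dots,v_{n,j})$. The variables with index $j$ form the \emph{$j$-th block}, which is never empty. Let $U\subset\Spec A$ be the open subset on which no block vanishes entirely. It is a product of $\delta$ punctured affine spaces.

A point of $U$ should be thought of as a chain of curves, which has a node at each $j<\delta$ with $s_j=0$.

\begin{lemma}\label{quotient}
There is a geometric quotient $\pi:U\to Q=U/\TT$, with $\pi$ affine and $Q$ projective over $K$. For every field $F\supset K$ the map $U(F)\to Q(F)$ is surjective.
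\end{lemma}

\begin{proof}
The linear form $e_j\mapsto\sqrt j$ is positive on the degrees of all variables, so $A_0=K$. We show that $U$ is the semistable locus for $\theta=e_1+\dots+e_\delta$, and that all stabilizers on $U$ are finite. This proves the first assertion.

A point is semistable if and only if $\theta$ lies in the cone spanned by the degrees of its nonzero coordinates. If the $j$-th block vanishes, all these degrees have $e_j$-coefficient at most $0$, so the point is unstable. Conversely, choose a nonzero coordinate in each block. Let $B$ be the set of $j$ for which the chosen coordinate is not $s_j$. It contains $\delta$. For consecutive elements $j'<j''$ of $B\cup\{0\}$ and $j'<j<j''$, put $c_j=(j-j')(j''-j)/2$. The $e_j$-coefficient of $\sum_{l\notin B}c_l\deg s_l$ is $1$ for $j\notin B$, and at most $0$ for $j\in B$. Hence $\theta$ lies in the cone. The chosen degrees are linearly independent, because Cartan matrices of type $A$ are invertible. So the stabilizer is finite.

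The scheme $Q$ is stratified by the quotients $O/\TT$, where $O\subset U$ runs over the coordinate tori. The character group of $O/\TT$ is the kernel of a homomorphism from the character group of $O$ to $\Lambda$, so it is a direct summand. Therefore $O\to O/\TT$ has a section.
\end{proof}

The last argument applies to weighted projective space as well. So the generic point $x\in V(L)$ is the image of a nonzero vector $v_0=(v_{0,0},\dots,v_{n,0})\in L^{n+1}$, and $f_b(v_0)=0$ for all $b$.

Taking $\TT$-invariants of $\pi_*$ is an exact functor from equivariant coherent sheaves on $U$ to coherent sheaves on $Q$. We write $t^\lambda$, $\lambda\in\Lambda$, for the basis of the group ring $\Z[\Lambda]$, and define a linear map $\chi:\Z[\Lambda]\to\Z$ by
\[\chi(t^\lambda)=\chi\bigl(Q,(\pi_*\sO_U(\lambda))^{\TT}\bigr)=\sum_q(-1)^q\dim H^q(U,\sO_U)_\lambda.\]
For $0\le j\le\delta$ we put
\[u_{a,j}=v_{a,j}\prod_{0<l<j}s_l^{\,w_a(j-l)}.\]
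Since $e_j+\sum_{0<l<j}(j-l)\deg s_l=je_1$, this element has degree $w_aje_1$.

\begin{lemma}\label{cohomology}
Let $k\ge0$. Then $H^q(U,\sO_U)_{ke_1}=0$ for $q>0$. The space $H^0(U,\sO_U)_{ke_1}$ has as a basis the monomials of degree $ke_1$ in the nonzero $u_{a,j}$ with $j\ge1$.
\end{lemma}

\begin{proof}
By the K\"unneth formula, $H^*(U,\sO_U)$ has a basis of Laurent monomials in which the exponents of each block are either all nonnegative or all negative. Those without a negative block lie in $H^0$. Take such a monomial of degree $ke_1$. Let $c_j$ be the exponent of $s_j$ for $0<j<\delta$, and put $c_0=k$ and $c_\delta=c_{\delta+1}=0$. Let $\mu_j$ be the sum over $a$ of $w_a$ times the exponent of $v_{a,j}$. The condition on the degree reads
\[\mu_j=c_{j-1}-2c_j+c_{j+1},\qquad1\le j\le\delta.\]
Suppose that some block is negative. Then some $c_j$ is negative; for the last block this follows from $c_{\delta-1}=\mu_\delta$. Let $j$ be the smallest index at which $c_j$ is minimal. Then $0<j<\delta$ and $\mu_j>0$. But $c_j<0$, so the $j$-th block is negative and $\mu_j\le0$, a contradiction.

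Thus all exponents are nonnegative. The displayed equations determine the $c_j$ from the $\mu_j$, by descending recursion. So the monomial is the product of the $u_{a,j}$ with the same exponents as the $v_{a,j}$.
\end{proof}

Let $I$ be the set of pairs $(b,k)$ with $1\le b\le r$, $0<k\le d_b\delta$ and $w\mid k$. Put
\[\eta=\prod_{(b,k)\in I}(1-t^{-ke_1})\in\Z[\Lambda].\]
The next lemma is the only place where the degree bound is used.

\begin{lemma}\label{pole}
If $m$ is large enough, there is a $\lambda\in\Lambda$ such that $\chi(t^\lambda\eta)$ is prime to $\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{cohomology}, for all large $c$ the integer $\chi(t^{cwe_1}\eta)$ is the coefficient of $z^c$ in the power series
\[H(z)=\frac{\prod_{b=1}^r\prod_{k=1}^{d_b\ell^m}(1-z^k)}{\prod_{a=0}^n\prod_{k=1}^{w_a\ell^m}(1-z^k)}.\]
So it suffices to show that the reduction of $H$ modulo $\ell$ is not a polynomial. Over $\mathbb F_\ell$, the order of vanishing of $1-z^k$ at $z=1$ is the largest power of $\ell$ dividing $k$. Let $\sigma(M)$ be the sum of these orders for $1\le k\le M$. Then $\sigma(\ell M)=(\ell-1)M+\ell\sigma(M)$, and therefore
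\[\sigma(\ell^mM)=m(\ell-1)\ell^{m-1}M+\ell^m\sigma(M).\]
Modulo $\ell$, the order of the pole of $H$ at $z=1$ is thus
\[m(\ell-1)\ell^{m-1}\Bigl(\sum_aw_a-\sum_bd_b\Bigr)+\ell^m\Bigl(\sum_a\sigma(w_a)-\sum_b\sigma(d_b)\Bigr).\]
Since $\sum w_a>\sum d_b$, this is positive for large $m$.
\end{proof}

From now on we fix such an $m$.

\subsection{The equations}
Put $u_a(\tau)=\sum_{j=0}^\delta u_{a,j}\tau^{w_aj}$, and expand
\[f_b(u_0(\tau),\dots,u_n(\tau))=\sum_{k=0}^{d_b\delta}G_{b,k}\,\tau^k.\]
Then $G_{b,k}\in A\otimes_KL$ is homogeneous of degree $ke_1$, and it is zero unless $(b,k)\in I$. It is a linear combination of products $\prod_hu_{a_h,j_h}$ with $\sum_hw_{a_h}=d_b$ and $\sum_hw_{a_h}j_h=k$. Write $c_+=\max(c,0)$. The exponent of $s_l$ in such a product satisfies
\begin{equation}\label{eq-convex}
\sum_hw_{a_h}(j_h-l)_+\ \ge\ (k-d_bl)_+,
\end{equation}
with equality if and only if all $j_h\le l$ or all $j_h\ge l$. We can therefore write
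\[G_{b,k}=F_{b,k}\prod_{0<l<\delta}s_l^{(k-d_bl)_+},\]
where $F_{b,k}\in A\otimes_KL$ is homogeneous of degree
\begin{equation}\label{eq-lambda}
\lambda_{b,k}=ke_1-\sum_{0<l<k/d_b}(k-d_bl)\deg s_l.
\end{equation}
Let $1\le i\le\delta$ and $k=d_bi$. By the equality case of \eqref{eq-convex}, only the products with all $j_h=i$ contribute to $F_{b,k}$ modulo $s_i$. Hence
\begin{equation}\label{eq-end}
F_{b,d_bi}\equiv f_b(v_i)\pmod{s_i},\qquad\lambda_{b,d_bi}=d_be_i.
\end{equation}
For $1\le i\le\delta$, let $C_i\subset U_L$ be the closed subscheme defined by
\[s_i=0\quad\text{and}\quad F_{b,k}=0\ \text{ for all $(b,k)\in I$ with }k\le d_bi.\]
On $C_i$ we have $v_i\ne0$, and $f_b(v_i)=0$ for all $b$. So $v_i$ defines a point $\bar v_i$ of $V$.

\begin{lemma}\label{chain}
Let $F\supset L$ be a field. For every point of $C_i(F)$ we have $[\bar v_i]=[x]$ in $G_0(V_F)$.
\end{lemma}

\begin{proof}
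Consider the set consisting of $0$ and of all $j\le i$ with $s_j=0$. It contains $i$, and $v_j\ne0$ for all of its elements. Let $j'<j''$ be two consecutive elements. It suffices to join $\bar v_{j'}$ and $\bar v_{j''}$ by a morphism $\PP^1_F\to V_F$. Put
\[c_a(\tau)=\sum_{j=j'}^{j''}v_{a,j}\Bigl(\tau^{j-j'}\prod_{j'<l<j}s_l^{\,j-l}\Bigr)^{w_a}\in F[\tau].\]
The $s_l$ that occur here are nonzero. So $c=(c_0,\dots,c_n)$ defines a morphism from $\PP^1_F$ to weighted projective space, which sends $0$ to $\bar v_{j'}$ and $\infty$ to $\bar v_{j''}$.

Let $d_bj'\le k\le d_bj''$. By the equality case of \eqref{eq-convex} for $l=j'$ and $l=j''$, only the products with all $j_h\in[j',j'']$ contribute to the value of $F_{b,k}$ at our point. (For $j'=0$ or $j''=\delta$ the corresponding bound is automatic.) These terms of $F_{b,k}$ involve only the $s_l$ with $j'<l<j''$. It follows that
\[f_b(c(\tau))=\sum_{k=d_bj'}^{d_bj''}F_{b,k}\prod_{j'<l<j''}s_l^{(k-d_bl)_+}\ \tau^{k-d_bj'}=0.\]
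Since $\PP^1_F$ is reduced, the morphism factors through $V_F$.
\end{proof}

The class of the Koszul complex on the equations of $C_i$ is
\[\eta_i=(1-t^{-\deg s_i})\prod_{(b,k)\in I,\ k\le d_bi}(1-t^{-\lambda_{b,k}})\in\Z[\Lambda],\]
where the equation $s_i$ and the first factor are omitted for $i=\delta$.

\begin{lemma}\label{ideal}
There are $i$ and $\lambda$ such that $\chi(t^\lambda\eta_i)$ is prime to $\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{pole}, it suffices to show that $\eta$ lies in the ideal generated by $\eta_1,\dots,\eta_\delta$. By \eqref{eq-lambda}, the factor of $\eta$ indexed by $(b,k)$ lies in the ideal generated by
\[1-t^{-\lambda_{b,k}}\qquad\text{and}\qquad1-t^{-\deg s_l}\quad(0<l<k/d_b).\]
So $\eta$ is a combination of products, each obtained by choosing one of these generators for every $(b,k)\in I$. If we always choose the first kind, the product is $\eta_\delta$. Otherwise let $i$ be the smallest $l$ that is chosen. For $k\le d_bi$ only indices $l<i$ are available, so there we have chosen the first kind. Hence the product is a multiple of $\eta_i$.
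\end{proof}

\begin{lemma}\label{constant}
For all $i$ and $\lambda$ there is a $\gamma\in G_0(V)$ with $\gamma_L\in J_x$ and $\chi(\gamma)=\chi(t^\lambda\eta_i)$.
\end{lemma}

\begin{proof}
Let $\sK'$ be the equivariant Koszul complex on $U$ of the elements $s_i$ (omitted for $i=\delta$) and $f_b(v_i)$, for those $b$ with $w\mid d_bi$. It is defined over $K$. For the other $b$, the polynomial $f_b(v_i)$ is zero. Let $U'\subset U$ be the reduced zero locus of these elements, and let $Q'=U'/\TT\subset Q$. The point $\bar v_i$ defines an invariant morphism $U'\to V$, and hence a morphism of projective $K$-schemes $y:Q'\to V$.

Let $\sK''$ be the Koszul complex on $U_L$ of the $F_{b,k}$ with $(b,k)\in I$ and $k<d_bi$. Put $\sK=\sK'_L\otimes\sK''(\lambda)$. By \eqref{eq-end}, this complex has class $t^\lambda\eta_i$, and its cohomology is supported on $C_i$. Let $\Sigma=\pi(C_i)\subset Q'_L$, with the reduced structure. The invariants of the cohomology sheaves of $\sK$ define a class $\zeta\in G_0(\Sigma)$ with $\chi(\zeta)=\chi(t^\lambda\eta_i)$. By Lemma~\ref{quotient}, every point $s\in\Sigma$ lifts to $C_i(k(s))$. So $\Sigma\to V_L$ is tied to $x$, by Lemma~\ref{chain}.

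The terms of $\sK''$ are sums of twists of the structure sheaf. In the Grothendieck group of equivariant coherent sheaves supported on $U'_L$, we therefore have
\[[\sK]=[\sK'_L]\cdot t^\lambda\prod_{(b,k)\in I,\ k<d_bi}(1-t^{-\lambda_{b,k}}).\]
The right-hand side does not involve $v_0$ and is defined over $K$. Taking invariants, we get a class $\gamma'\in G_0(Q')$ such that $\gamma'_L$ is the image of $\zeta$. The class $\gamma=y_*\gamma'$ has the required properties.
\end{proof}

\section{Proofs}\label{sec-proofs}

\begin{proof}[\bf Proof of Theorem \ref{nu-one}]
By Lemmas~\ref{ideal} and~\ref{constant}, for every prime $\ell$ the number $\nu(V)$ divides an integer prime to $\ell$. Hence $\nu(V)=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{annihilator}]
We may assume that $Y$ is affine. Let $\alpha\in H^i(X,\sO_X)$ with $i\ge0$. We have to find $\beta\in H^i(Y,\sO_Y)$ with $N\alpha=f^*\beta$. By Lemma~\ref{injective}, it suffices to obtain this equality on some integral scheme that is proper and birational over $X$.

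(1) Embed $X_K$ into a projective space over $K$, and let $\overline V$ be its closure in the projective space over $Y$. The closure of the graph of $\overline V\dashrightarrow X$ is proper over $\overline V$, and it is an isomorphism over an open set containing $X_K$. So it is dominated by a blow-up $W\to\overline V$ with center outside this open set \cite[Tag~081T]{Stacks}. Then $W$ is projective over $Y$, proper and birational over $X$, and has generic fiber $X_K$. We conclude by applying Proposition~\ref{diagonal} to $W\to Y$.

(2) After replacing $X$ by $\PP^s_X$, we may assume that $K_m=K(X)$. Choose integral projective $Y$-schemes $Z_j$ with function fields $K_j$, together with morphisms $Z_m\to\dots\to Z_0=Y$. By Chow's lemma we can arrange that $Z_m$ maps birationally to $X$.

Let $j\geq1$. A class in $H^i_{\bir}(Z_j)$ is represented on some modification $W\to Z_j$. The generic fiber of $W\to Z_{j-1}$ is a projective variety birational to $V_j$. By Propositions~\ref{diagonal} and~\ref{birational},
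\[\nu(V_j)\cdot H^i_{\bir}(Z_j)\subset\operatorname{im}\bigl(H^i_{\bir}(Z_{j-1})\to H^i_{\bir}(Z_j)\bigr).\]
Hence the class of $N\alpha$ in $H^i_{\bir}(Z_m)$ comes from $H^i_{\bir}(Y)$. Finally, $\nu(\Spec K)=1$. So Proposition~\ref{diagonal}, applied to the modifications of the regular scheme $Y$, shows that this class comes from $H^i(Y,\sO_Y)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The map $\sO_Y\to f_*\sO_X$ is injective because $f$ is dominant. By Theorem~\ref{nu-one}, we can apply Theorem~\ref{annihilator} with $N=1$. We use (1) under the first hypothesis, and (2) with $m=1$ and $s=0$ under the second.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{fibers}]
Assertion (1) follows from $Rf_*\sO_X=\sO_Y$ by cohomology and base change. For (2), let $f_p:X_p\to Y_p$ be the reduction modulo $p$. Either $p$ is zero on both $X$ and $Y$, or it is a nonzerodivisor on both. In each case Theorem~\ref{main} gives $Rf_{p*}\sO_{X_p}=\sO_{Y_p}$. The Artin--Schreier sequence then gives $Rf_{p*}\Z/p=\Z/p$ in the \'etale topology. Now apply proper base change.
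\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{singular}]
Let $g:Y\to S$ be the projection, which is surjective because $r\le n$. The defining forms are a regular sequence and $\sum d_b\le n$, so the Koszul resolution gives $Rg_*\sO_Y=\sO_S$. The generic fiber of $g\pi$ is birational to a smooth variety of small degree. Hence $R(g\pi)_*\sO_X=\sO_S$ by Theorem~\ref{main}. Thus the cone $C$ of $\sO_Y\to R\pi_*\sO_X$ satisfies $Rg_*C=0$.

By the birational case of Theorem~\ref{main}, the sheaves $\sH^i(C)$ are supported on a closed subset that is finite over $S$. Therefore $g_*\sH^i(C)=\sH^i(Rg_*C)=0$ for all $i$, and this implies $C=0$.
\end{proof}

\end{document}
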